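\documentclass[a4paper,12pt]{article}
\usepackage[text={6.5in,8.6in},centering]{geometry}
\usepackage{amsthm,amsmath,amssymb}
\numberwithin{equation}{section}
\allowdisplaybreaks
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\hk}{\mathsf{p}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\calZ}{\mathcal{Z}}

\title{\bf A KPZ limit theorem for spde's with application to the stochastic wave equation}
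\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{center}
\begin{minipage}{5in}
\footnotesize\textbf{Abstract:}
We give conditions on the kernel of an spde with linear multiplicative space-time white noise under which the normalized square of the solution converges to the parabolic Anderson model, the exponential of the KPZ equation. Both the kernel and the solution may change sign. Our application is the undamped wave equation on the line with mass $\nu\ge0$ and $N$ components. It covers the scalar equation with positive mass and weak noise, and the massless equation with many components. We then exchange the scaling limit with the long-time limit. This gives the moment Lyapunov exponents of all positive orders, and the almost sure exponent, up to and including the first term that detects intermittency. All constants are explicit.
\end{minipage}
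\end{center}

\section{Introduction}

Let $N\ge1$, $\nu\ge0$ and $\lambda>0$, and let $\dot W$ be an $N\times N$ matrix of independent space-time white noises. We study the long-time behavior of the $\R^N$-valued solution of
\begin{equation}\label{E:Wave}
\left(\frac{\partial^2}{\partial t^2}-\frac{\partial^2}{\partial x^2}+\nu^2\right)u(t,x)
=\frac{\lambda}{\sqrt N}\,\dot W(t,x)\,u(t,x),\qquad t>0,\ x\in\R.
\end{equation}
For $N=1$ and $\nu=0$, this is the \emph{hyperbolic Anderson model}. When the initial data are constant, its moment Lyapunov exponents are
\[
\overline m_p=\limsup_{t\to\infty}\frac1t\log\E|u(t,0)|^p,\qquad
\underline m_p=\liminf_{t\to\infty}\frac1t\log\E|u(t,0)|^p,\qquad p>0.
\]

The natural point of comparison is the parabolic Anderson model
\begin{equation}\label{E:SHE}
\frac{\partial Z}{\partial t}=\frac12\frac{\partial^2Z}{\partial x^2}+Z\dot\calW,\qquad Z(0,\cdot)=\mu,
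\end{equation}
driven by a scalar space-time white noise. It has a unique solution $Z^\mu$ for every non-negative measure $\mu$ with at most exponential growth \cite{CDheat}, and $\log Z^\mu$ is the solution of the Kardar--Parisi--Zhang (KPZ) equation. For $\mu=\delta_0$, the Lyapunov exponent of order $q>0$ is given by Kardar's formula
\begin{equation}\label{E:Kardar}
\Lambda(q)=\frac{q^3-q}{24}
\end{equation}
(see \cite{Kardar,DT}), and $\log Z(t,0)+t/24$ has Tracy--Widom fluctuations of order $t^{1/3}$ \cite{ACQ}.

Work on the wave equation has concentrated on moments. Dalang and Mueller \cite{DM} bounded the Lyapunov exponents in dimension three. For \eqref{E:Wave} with $N=1$ and $\nu=0$, Conus, Joseph, Khoshnevisan and Shiu \cite{CJKS} proved that $\overline m_p\le Kp^{3/2}$. Chen and Dalang \cite{CD} expressed the second moment through the kernel $\calK$, the sum of the convolution powers of $\lambda^2G^2$, where $G$ is the fundamental solution, and they found $m_2=\lambda/\sqrt2$. Chen, Guo and Song \cite{CGS} obtained a lower bound of order $p^{3/2}$. For colored noises, see Balan and Song \cite{BS} and the recent exact asymptotics of Balan, Chen and Wang \cite{BCW}. These results leave open whether the wave equation shares the KPZ statistics of \eqref{E:SHE}. The main obstacle is that $u$ changes sign, so there is no comparison principle, no polymer measure and no Cole--Hopf transform.

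We show that the \emph{square} of the solution is governed by \eqref{E:SHE}. Define $\gamma>0$, $\ell\ge1$ and $\eps>0$ by
\begin{equation}\label{E:Param}
\gamma\sqrt{\gamma^2+4\nu^2}=\frac{\lambda^2}{2},\qquad
\ell=\sqrt{1+\frac{4\nu^2}{\gamma^2}},\qquad
\eps=\frac{4\ell(\ell^2+3)}{N(\ell^2+1)^2}.
\end{equation}
Here $\gamma$ is the growth rate of the second moment, and $\eps$ is comparable to $1/(N\ell)$. Two cases in which $\eps\to0$ are
\begin{itemize}
\item $N=\nu=1$ and $\lambda\to0$, where $\gamma\sim\lambda^2/4$ and $\eps\sim\lambda^2/2$;
\item $\nu=0$ and $N\to\infty$, where $\gamma=\lambda/\sqrt2$ and $\eps=4/N$.
\end{itemize}
Set $t_\eps=t/(\gamma\eps^2)$ and $x_\eps=x/(\gamma\eps)$. Theorem \ref{T:Wave} states that whenever $\eps\to0$,
\[
e^{-\gamma t_\eps}\,|u(t_\eps,x_\eps)|^2\ \Longrightarrow\ Z^\mu(t,x)
\]
after integration against test functions, where $\mu$ is computed from the initial data. At a single point, the scalar solution converges in law to $\xi\sqrt{Z^\mu(t,x)}$, with $\xi$ an independent standard normal variable. Compactly supported data lead to $\mu=\delta_0$, and hence to the Tracy--Widom law (Corollary \ref{C:TW}).

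In our other results, time tends to infinity first, with the parameters fixed. Theorem \ref{T:Mom} gives a hyperbolic version of Kardar's formula: for every $p>0$, both $\underline m_p$ and $\overline m_p$ equal
\[
\frac{p\gamma}{2}+\gamma\eps^2\left(\frac{p(p^2-4)}{192}+o(1)\right)\qquad\text{as }\eps\to0.
\]
For $N=\nu=1$, the second term is $\lambda^6p(p^2-4)/3072+o(\lambda^6)$. Theorem \ref{T:AS} shows that a solution with compact support grows almost surely at rate $\gamma/2-\gamma\eps^2(1/48+o(1))$.

The proof starts from a pathwise version of the second moment formula of \cite{CD}. The quadratic variation of the stochastic integral that defines $u$ is its mean plus the convolution of $\calK$ with a martingale term. After rescaling, $\calK$ becomes the heat kernel. The solution is locally Gaussian, and this allows us to compute the bracket of the martingale term. The limit is then identified by a martingale problem, as in Bertini and Giacomin \cite{BG}. The convergence is uniform over initial states, and this uniformity replaces the comparison principle in the long-time analysis.

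The KPZ equation has been derived from particle systems \cite{BG}, directed polymers \cite{AKQ} and parabolic growth models \cite{HQ}. For polymers, Nakashima \cite{Nak} exchanged the scaling and long-time limits by coarse graining, as we also do. A \emph{damped} wave equation converges to a heat equation in the small mass limit \cite{CF}, but there the solution itself converges and the noise is unchanged. Sums over directed paths with random signs were studied in the physics literature in \cite{MKSW}. Log-normal energy statistics for waves in a spatially uniform random medium appear in \cite{CCPS}, and local Gaussianity of paraxial waves is proved in \cite{BN}. We are not aware of an earlier derivation of the KPZ equation from an undamped wave equation.

Our results need a small parameter. The case $N=1$, $\nu=0$ has $\eps=4$ and is not covered, and the Tracy--Widom law is obtained only as an iterated limit.

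Section \ref{S:Abstract} proves the limit theorem for a general integral equation. Section \ref{S:Wave} applies it to \eqref{E:Wave}. Section \ref{S:Lyap} treats the Lyapunov exponents, using facts about \eqref{E:SHE} that are collected in the appendix.

\section{Stochastic integral equations with dispersive kernels}\label{S:Abstract}

Points of space-time are written $a=(t_a,x_a)$, and $\star$ denotes space-time convolution. Functions given for $t\ge0$ are extended by zero. We write $\|\cdot\|_q$ for the norm of $L^q(\Omega)$, $(\calF_t)$ for the filtration of $W$, and $\hk(t,x)=(2\pi t)^{-1/2}e^{-x^2/(2t)}$.

\subsection{Assumptions}

We consider a sequence of quadruples $(\eta,N,g,j)$ with $\eta\to0$, where $g$ is a real function and $j$ is a deterministic $\R^N$-valued function on $\R_+\times\R$. The index of the sequence is suppressed, and all estimates are for small $\eta$. Constants $K$ and $c>0$ may change from line to line. They may depend on a time horizon $T$, a moment order and a test function, but not on the index.

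The equation, in the sense of Walsh \cite{Walsh}, is
\begin{equation}\label{E:Int}
v=j+I,\qquad I(a)=\int g(a-w)\,M(\ud w),\qquad M(\ud w)=N^{-1/2}\,W(\ud w)\,v(w).
\end{equation}
The components of $M$ are orthogonal martingale measures, each with covariance measure $N^{-1}|v|^2\ud w$. Define
\[
P=g^2,\qquad R=\sum_{n\ge1}P^{\star n},\qquad C(a)=\int g(w)g(w+a)\,\ud w,\qquad
h=\frac{2}{\eta\sqrt N}\,C\,1_{\{t>0\}}.
\]

\begin{assumption}[Localization]\label{A:Loc}
$\|g\|_{L^2}=\|h\|_{L^2}=1$, and
\[
|g(t,x)|\le K\eta^{-K}\exp\left(-ct/\eta-c|x|/\sqrt\eta\right).
\]
\end{assumption}

\begin{assumption}[Diffusive limit of the second moment]\label{A:Ren}
For each $T$, on $]0,T]\times\R$ we have $\eta R\le K(t+\eta)^{-K}e^{-2|x|}$, and $\eta R\to\hk$ both locally uniformly and in $L^2(e^{2|x|}\ud t\,\ud x)$.
\end{assumption}

\begin{assumption}[Dispersion]\label{A:Disp}
The space-time Fourier transform of $g$ satisfies $\|\hat g\|_{L^\infty}\le K\eta\sqrt N$. Moreover,
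\[
\frac1{\eta N}\int_\R\sup_x|C(t,x)|\,\ud t\to0,\qquad \eta\|h^2\|_{L^2}\to0,\qquad \frac1N\Big(\int gh\Big)^2\to0.
\]
\end{assumption}

\begin{assumption}[Initial data]\label{A:Data}
For all $t\ge0$, $\int e^{-|x|/2}|j(t,x)|^2\,\ud x\le Ke^{-ct/\eta}$. The measures $\big(\eta^{-1}\int_0^\infty|j(t,x)|^2\ud t\big)\ud x$ converge vaguely to a measure $\mu$.
\end{assumption}

We call a quantity \emph{negligible} if it is $O(\eta^n)$ for all $n$. The function $h$ satisfies a pointwise bound of the same form as $g$. Therefore $g$ and $h$ are negligible outside $\{t\le\sqrt\eta,\ |x|\le\eta^{1/4}\}$, even after multiplication by $e^{K|x|}$. In particular $\int e^{2|x|}P\to1$. The contribution of $j$ from times bounded away from $0$ is also negligible. Since $P\le R$ and $\hk$ is square integrable near $t=0$, Assumption \ref{A:Ren} gives
\begin{equation}\label{E:P2}
\eta\|P\|_{L^2}\to0.
\end{equation}

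\subsection{Main theorem}

The Burkholder--Davis--Gundy (BDG) inequality holds in $\R^N$ with constants independent of $N$. For deterministic $k$ and $q\ge1$, it gives
\begin{equation}\label{E:BDG}
\Big\|\int k\,\ud M\Big\|_{2q}^2\le K\Big\|\int k^2|v|^2\Big\|_q\le K\int k^2\|v\|_{2q}^2 .
\end{equation}
For fixed $\eta$, Picard iteration for $I$ is therefore a contraction in the norm $\sup e^{-\beta t-|x|/4}\|I\|_{2q}$ when $\beta$ is large. So \eqref{E:Int} has a unique solution, and $\|I\|_{2q}^2\le K_\eta e^{|x|/2}$ on $[0,T]\times\R$. This a priori bound justifies the iterations and the uses of the stochastic Fubini theorem below. The central object is the quadratic variation
\[
V=P\star|v|^2 .
\]

\begin{theorem}\label{T:Main}
Under Assumptions \ref{A:Loc}--\ref{A:Data}, the following hold.\\
(1) The finite-dimensional distributions of $V$ on $]0,\infty[\,\times\R$ converge to those of $Z^\mu$, and each $V(a)$ is bounded in every $L^q(\Omega)$.\\
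(2) For bounded Borel functions $\psi$ with compact support, $\int\psi|v|^2$ is bounded in every $L^q(\Omega)$ and converges in law to $\int\psi Z^\mu$, jointly for finitely many $\psi$.\\
(3) Let $t_a>0$. On an extension of the probability space there are a random variable $V'\ge0$ and an independent standard Gaussian vector $\xi\in\R^N$ such that
\[
V(a)-V'\to0\quad\text{and}\quad I(a)-\sqrt{V'/N}\;\xi\to0\qquad\text{in every }L^q(\Omega).
\]
\end{theorem}

\subsubsection{Some lemmas and propositions}

For $q\ge2$, set $A=\|V\|_q$. By \eqref{E:BDG}, $\|v\|_{2q}^2\le K(|j|^2+A)$. We use the letter $g$ also for the operator of convolution by $g$ on $L^2(\R^2)$. Its adjoint is $g^*$ and its norm is $\|\hat g\|_{L^\infty}$.

Let $v_s(a)=\E[v(a)|\calF_s]$. It\^o's formula for this martingale in $s$ gives
\begin{equation}\label{E:Ito}
|v_s(a)|^2-|j(a)|^2-\int_{t_w\le s}P(a-w)|v(w)|^2\,\ud w=2\int_{t_w\le s}g(a-w)\,v_{t_w}(a)\cdot M(\ud w).
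\end{equation}
Let $\phi$ vanish for $t>T$ and satisfy $\sup e^{|x|}|\phi|<\infty$. Denote by $\Xi_s(\phi)$ the integral of \eqref{E:Ito} against $\eta^{-1}\phi(a)\,\ud a$. This is a continuous martingale with terminal value
\[
\Xi(\phi)=\eta^{-1}\int\phi\,\big(|v|^2-|j|^2-V\big)
\]
and bracket
\begin{equation}\label{E:Bracket}
\langle\Xi(\phi)\rangle_s=\frac4{\eta^2N}\int_{t_w\le s}|Y_\phi(w)|^2|v(w)|^2\,\ud w .
\end{equation}
Here
\[
Y_\phi(w)=g^*(\phi j)(w)+\int_{t_{w'}<t_w}H_\phi(w,w')\,M(\ud w'),
\]
and $H_\phi(w,w')=\int\phi(a)g(a-w)g(a-w')\,\ud a$ is the kernel of $g^*\phi g$.

Write $|v|^2=V+|j|^2+(|v|^2-|j|^2-V)$ in the definition of $V$ and iterate. We obtain the pathwise form of the second moment formula:
\begin{equation}\label{E:Renewal}
V(a)=V_0(a)+\Xi\big(\eta R(a-\cdot)\big),\qquad V_0=R\star|j|^2 .
\end{equation}

\begin{lemma}\label{L:Basic}
For $\phi,F\ge0$, let $S_F$ be the non-negative operator $\phi^{1/2}gFg^*\phi^{1/2}$. Set
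\[
b=\eta^{-1}\int\phi\,\big(|j|^2+P\star|j|^2\big),\qquad
\alpha_s=\int\phi^2\,P\star\big(A^21_{\{t\le s\}}\big),\qquad
\varrho=\frac{\|S_{|j|^2}\|_{\rm op}}{\eta N}.
\]
Then $\varrho\le b$ and
\begin{equation}\label{E:Basic1}
\|\langle\Xi(\phi)\rangle_s\|_{q/2}\le K\big(\alpha_s+b\sqrt{\alpha_s}+b\varrho\big).
\end{equation}
Consequently, for $\phi$ of either sign, with $b$ computed from $|\phi|$,
\begin{equation}\label{E:Basic2}
\|\Xi(\phi)\|_q\le K\big(b+\sqrt{\alpha_T}\big).
\end{equation}
The constants do not depend on $\phi$ or $j$.
\end{lemma}

\begin{proof}
Let $F=A1_{\{t\le s\}}$ and $B=|j|^2+F$. By the inequalities of Minkowski and H\"older and by \eqref{E:BDG}, the left-hand side of \eqref{E:Basic1} is at most
\[
\frac K{\eta^2N}\Big(\int B\,|g^*(\phi j)|^2+\iint H_\phi(w,w')^2B(w)B(w')\Big)
\le\frac K{\eta^2N}\Big(\eta b\,\|S_B\|_{\rm op}+\|S_B\|_{\rm HS}^2\Big).
\]
We have $S_B=S_{|j|^2}+S_F$. The trace of $S_{|j|^2}$ is $\int\phi\,P\star|j|^2\le\eta b$. Hence $\varrho\le b$ and $\|S_{|j|^2}\|_{\rm HS}^2\le\eta^2Nb\varrho$. Next, $H_\phi$ is symmetric and $H_\phi(w,\cdot)=g^*\big(\phi\,g(\cdot-w)\big)$. So Assumption \ref{A:Disp} gives
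\[
\|S_F\|_{\rm op}^2\le\|S_F\|_{\rm HS}^2\le\int F(w)^2\,\|H_\phi(w,\cdot)\|_{L^2}^2\,\ud w\le\|\hat g\|_{L^\infty}^2\,\alpha_s\le K\eta^2N\alpha_s .
\]
This proves \eqref{E:Basic1}. For \eqref{E:Basic2}, apply the BDG inequality to the positive and negative parts of $\phi$.
\end{proof}

\begin{lemma}\label{L:Moments}
On $]0,T]\times\R$ we have $A^2+P\star A^2\le Kt^{-K}e^{2|x|}$. For $0<\delta\le T$,
\begin{equation}\label{E:A2}
\limsup_{\eta\to0}\int_0^\delta\!\!\int_\R e^{-2|x|}A^2\le K\sqrt\delta .
\end{equation}
Moreover,
\begin{equation}\label{E:Sup}
\|\Xi(\phi)\|_q\le K\sup e^{|x|}|\phi|,\quad\text{with $K$ independent of $\phi$.}
\end{equation}
\end{lemma}

\begin{proof}
For $\phi=\eta R(a-\cdot)$ we have $b\le2V_0(a)$. By \eqref{E:Renewal} and \eqref{E:Basic2},
\[
A^2\le KV_0^2+\kappa\star A^2,\qquad\kappa=K(\eta R)^2\star P .
\]
By Assumption \ref{A:Ren}, we can fix $\beta$ so that $\int_0^T\!\int e^{-\beta t+2|x|}\kappa\le1/2$ for all small $\eta$. Iteration gives
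\begin{equation}\label{E:Neumann}
A^2\le K\sum_{n\ge0}\kappa^{\star n}\star V_0^2 .
\end{equation}
Apply Young's inequality twice, noting that $\eta^{-1}\int e^{-|x|}|j|^2\le K$:
\[
\int_0^\delta\!\!\int e^{-2|x|}A^2\le K\int_0^\delta\!\!\int e^{-2|x|}V_0^2\le K\int_0^\delta\!\!\int e^{2|x|}(\eta R)^2 .
\]
This proves \eqref{E:A2}, and \eqref{E:Sup} follows from \eqref{E:Basic2}.

For the pointwise bound, split the integral defining $V_0(t,x)$ at time $t/2$. Assumptions \ref{A:Ren} and \ref{A:Data} give
\[
V_0\le K\big(t^{-K}+\eta^{-K}e^{-ct/\eta}\big)e^{|x|}\le Kt^{-K}e^{|x|}.
\]
Likewise $(\eta R)^2$ and $P$ are at most $Kt^{-K}e^{-2|x|}$. Now, if $0\le f_i\le Kt^{-K}$ on $]0,T]\times\R$, then
\[
f_1\star\dots\star f_n\le K(n/t)^K\sum_i\prod_{l\ne i}\|f_l\|_{L^1([0,T]\times\R)},
\]
because one of the $n$ time increments is at least $t/n$. We apply this with the weight $e^{-\beta t+2|x|}$ on kernels and the weight $e^{-\beta t-2|x|}$ on $V_0^2$ and $A^2$. It gives first $\kappa\le Kt^{-K}e^{-2|x|}$. It then bounds the $n$-th term of \eqref{E:Neumann} by $K(n+1)^K2^{-n}t^{-K}e^{2|x|}$, which is summable. A last application bounds $P\star A^2$.
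\end{proof}

\begin{lemma}\label{L:Average}
Let $t_a>0$.\\
(i) If $a_\eta\to a$ and $a'_\eta\to a$, then $\|V(a_\eta)-V(a'_\eta)\|_q\to0$.\\
(ii) For $k\in\{g^2,h^2,gh\}$, we have $\big\|(k\star|v|^2)(a)-V(a)\int k\big\|_q\to0$.
\end{lemma}

\begin{proof}
(i) By \eqref{E:Renewal}, the difference is $\eta^{-1}\int\phi|j|^2+\Xi(\phi)$, where $\phi=\eta R(a_\eta-\cdot)-\eta R(a'_\eta-\cdot)$. Split $\phi$ at time $t_a/2$ and use Assumption \ref{A:Ren}. The earlier part satisfies $\sup e^{|x|}|\phi|\to0$, so \eqref{E:Sup} applies. For the later part, $b$ is negligible and $\alpha_T\le K\int e^{2|x|}\phi^2\to0$ by Lemma \ref{L:Moments}, so \eqref{E:Basic2} applies.

(ii) Write
\[
(k\star|v|^2)(a)=(k\star|j|^2)(a)+(k\star V)(a)+\Xi\big(\eta k(a-\cdot)\big).
\]
The first term is negligible. Since $\|k\|_{L^1}\le1$ and $k$ concentrates at the origin, part (i) shows that the second term is $V(a)\int k+o(1)$. By \eqref{E:Basic2}, the norm of the third is at most $K\eta\|k\|_{L^2}$ plus a negligible quantity. This tends to $0$ by \eqref{E:P2}, Assumption \ref{A:Disp} and the Cauchy--Schwarz inequality.
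\end{proof}

The next lemma expresses the local Gaussianity of the solution. Define
\[
y(a)=\int h(a-w)\,M(\ud w),\qquad D=|I|^2|y|^2-V^2 .
\]

\begin{lemma}\label{L:Gauss}
Part (3) of Theorem \ref{T:Main} holds. If $\psi$ is bounded, with compact support in $\{t>0\}$, then $\int\psi D\to0$ in $L^2(\Omega)$.
\end{lemma}

\begin{proof}
Fix $a$, and set $s=t_a-\sqrt\eta$ and $V'=V(s,x_a)$. Then $V'$ is $\calF_s$-measurable, and $V(a)-V'\to0$ by Lemma \ref{L:Average}(i). Let $X$ and $\tilde X$ be the integrals defining $I(a)$ and $y(a)$, restricted to $t_w>s$. The omitted parts are negligible.

The components of $X$ are terminal values of orthogonal martingales with a common bracket. By the Dambis--Dubins--Schwarz theorem, $X=N^{-1/2}B(\sigma)$. Here $B$ is a Brownian motion in $\R^N$ that is independent of $\calF_s$, and $\sigma=\int_{t_w>s}P(a-w)|v(w)|^2\ud w$. Both $\sigma$ and $V'$ are stopping times of the time-changed filtration. Hence
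\[
\|X-N^{-1/2}B(V')\|_{2q}^2\le K\|\sigma-V'\|_q\to0,
\]
which proves (3).

Apply the same time change to each of the real variables $\sqrt NX^i$, $\sqrt N\tilde X^l$ and $\sqrt N(X^i\pm\tilde X^l)$. By Lemma \ref{L:Average}(ii), their brackets are $V'$, $V'$ and $V'(2\pm2\delta_{il}\int gh)$, up to errors that tend to $0$ in every $L^q(\Omega)$, uniformly in $i,l$. Their fourth moments given $\calF_s$ are therefore three times the squares of these quantities, up to $o(1)$ in $L^2(\Omega)$. Use the identity $12x^2z^2=(x+z)^4+(x-z)^4-2x^4-2z^4$ and average over $i$ and $l$:
\[
\E\big[|X|^2|\tilde X|^2\,\big|\,\calF_s\big]=V'^2\Big(1+\frac2N\Big(\int gh\Big)^2\Big)+o(1).
\]
By Assumption \ref{A:Disp}, $\E[D(a)|\calF_s]\to0$ in $L^2(\Omega)$. The field $D$ is adapted, and it is bounded in $L^2(\Omega)$ on the support of $\psi$ by \eqref{E:BDG} and Lemma \ref{L:Moments}. So $\E[D(a)D(a')]\to0$ whenever $t_a\ne t_{a'}$, and bounded convergence completes the proof.
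\end{proof}

\begin{proposition}\label{P:Bracket}
For $\phi\in C_c(\R_+\times\R)$ and $s>0$,
\[
\langle\Xi(\phi)\rangle_s-\int_0^s\!\!\int_\R\phi^2V^2\to0\qquad\text{in }L^1(\Omega).
\]
\end{proposition}

\begin{proof}
Choose $L$ so that $\phi$ vanishes for $|x|\ge L-1$, and let $0<\delta<s$.

\emph{Times in $[\delta,s]$.} In \eqref{E:Bracket}, the region $|x_w|>L$ and all terms containing $j$ are negligible. By uniform continuity of $\phi$,
\[
\big\|H_\phi(w,\cdot)-\phi(w)C(w-\cdot)\big\|_{L^2}\le\|\hat g\|_{L^\infty}\big\|(\phi-\phi(w))\,g(\cdot-w)\big\|_{L^2}=o(\eta\sqrt N),
\]
uniformly in $w$. The kernel on the left is negligible away from $w$, and $A$ is bounded near $w$. Hence \eqref{E:BDG} gives
\[
\Big\|\frac2{\eta\sqrt N}Y_\phi(w)-\phi(w)y(w)\Big\|_4\to0\qquad\text{uniformly on }[\delta,s]\times[-L,L].
\]
The increment of the bracket over $[\delta,s]$ is thus $\int_\delta^s\!\int\phi^2|I|^2|y|^2+o(1)$. By Lemma \ref{L:Gauss}, this equals $\int_\delta^s\!\int\phi^2V^2+o(1)$.

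\emph{Times in $[0,\delta]$.} In view of \eqref{E:A2}, it remains to prove that
\[
\lim_{\delta\to0}\limsup_{\eta\to0}\E\langle\Xi(\phi)\rangle_\delta=0 .
\]
We may assume that $\phi\ge0$. In \eqref{E:Basic1} we have $b\le K$ and $\limsup_\eta\alpha_\delta\le K\sqrt\delta$, so it is enough to show that $\varrho\to0$. Let $F=|j|^21_{\{|x|\le L\}}$. The operator $S_{|j|^2-F}$ has negligible trace. Since $g^*\phi g\le Kg^*g$ and $g^*g$ is convolution by $C$, Schur's test and Assumption \ref{A:Data} give
\begin{equation}\label{E:Schur}
\|S_F\|_{\rm op}\le K\|F^{1/2}g^*gF^{1/2}\|_{\rm op}\le K\sup_w\,(|C|\star F)(w)\le K\int_\R\sup_x|C(t,x)|\,\ud t .
\end{equation}
The right-hand side is $o(\eta N)$ by Assumption \ref{A:Disp}.
\end{proof}

\subsubsection{Proof of Theorem \ref{T:Main}}

Part (3) is in Lemma \ref{L:Gauss}. Fix $T$ and let $\mathbb H=L^2([0,T]\times\R,e^{-3|x|}\ud t\,\ud x)$.

\emph{Step 1: tightness.} By \eqref{E:A2} and Lemma \ref{L:Average}(i), $V$ can be approximated in $L^2(\Omega;\mathbb H)$, to any given accuracy and for all small $\eta$, by a step function on a fixed finite grid in $\{t>0\}$. The coefficients are values of $V$, which are bounded in $L^2(\Omega)$. So the laws of $V$ are tight in $\mathbb H$.

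The brackets $\langle\Xi(\phi)\rangle$ are monotone, so Proposition \ref{P:Bracket} shows that they are tight in $C[0,T]$. The same then holds for the martingales \cite[Theorem VI.4.13]{JS}. Take a countable dense $\mathbb Q$-linear family of functions $\phi\in C_c([0,T[\,\times\R)$. Along a subsequence, $V$ and these martingales converge jointly in law, to $Z$ and $\Xi^\infty(\phi)$.

\emph{Step 2: identification.} By Fatou's lemma, $\E\int_0^T\!\int e^{-2|x|}Z^2<\infty$. The moment bounds and Proposition \ref{P:Bracket} show that the $\Xi^\infty(\phi)$ are continuous martingales in the filtration that they generate together with $Z$. They are linear in $\phi$, with brackets $\int_0^s\!\int\phi^2Z^2$. By isometry, they extend to an orthogonal martingale measure with covariance $Z^2\ud t\,\ud x$.

Choose a predictable version of $Z$ and an independent white noise $\calW'$. As in \cite{KS},
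\[
\calW=Z^{-1}1_{\{Z\ne0\}}\,\Xi^\infty+1_{\{Z=0\}}\,\calW'
\]
is a space-time white noise, and $\Xi^\infty(\phi)=\int\phi Z\,\ud\calW$.

Let $\psi\in C_c(]0,T[\,\times\R)$, and set
\[
\phi_\eta(w)=\int\psi(a)\,\eta R(a-w)\,\ud a,\qquad\phi(w)=\int\psi(a)\,\hk(a-w)\,\ud a .
\]
By Assumption \ref{A:Ren}, $\sup_{t\ge0,x}e^{|x|}|\phi_\eta-\phi|\to0$. In the same norm, $\phi$ is a limit of continuous functions with compact support. By \eqref{E:Renewal}, $\int\psi V=\eta^{-1}\int\phi_\eta|j|^2+\Xi(\phi_\eta)$. Passing to the limit with \eqref{E:Sup} and Assumption \ref{A:Data}, we find
\[
\int\psi Z=\int\phi(0,x)\,\mu(\ud x)+\int\phi Z\,\ud\calW .
\]
So $Z$ satisfies the mild form of \eqref{E:SHE} at almost every point. Let $Z^\mu$ be the solution driven by $\calW$, and let $f=\E(Z-Z^\mu)^2$. Then $f=\hk^2\star f$ a.e. Also $\int_0^T\!\int e^{-2|x|}f<\infty$, since $\E(Z^\mu)^2$ is given by a series like \eqref{E:Neumann}. Convolution by $\hk^2$ is a strict contraction of $L^1(e^{-\beta t-2|x|})$ on $[0,T]\times\R$ for large $\beta$. Hence $f=0$, and $V$ converges in law to $Z^\mu$ in $\mathbb H$.

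\emph{Step 3: conclusion.} By Lemma \ref{L:Average}(i) and the continuity of $Z^\mu$, point values can be approximated by local averages. Together with Lemma \ref{L:Moments}, this gives (1). Part (2) follows because
\[
\int\psi|v|^2-\int\psi V=\int\psi|j|^2+\eta\,\Xi(\psi),
\]
which is $O(\eta)$ in every $L^q(\Omega)$ by \eqref{E:Sup}. \qed

\section{Stochastic wave equation}\label{S:Wave}

\subsection{Convergence to the KPZ equation}

Let $\mathsf J_0$ and $\mathsf I_0$ be the Bessel and modified Bessel functions of order zero, and write $\tau=\sqrt{t^2-x^2}$. The fundamental solution of \eqref{E:Wave} is
\[
G(t,x)=\tfrac12\mathsf J_0(\nu\tau)1_{\{|x|<t\}}.
\]
We allow initial data $(u_0,u_1)\in L^2_{loc}\times H^{-1}_{loc}$, a class that contains the one in \cite{CD}. Let $J$ be the solution of the homogeneous equation with these data, so that $u=J+\lambda N^{-1/2}G\star(\dot Wu)$. With the notation \eqref{E:Param}, set $\vartheta=1+\ell^{-2}$ and
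\begin{gather*}
v(t,x)=e^{-\gamma t_\eps/2}u(t_\eps,x_\eps),\qquad j(t,x)=e^{-\gamma t_\eps/2}J(t_\eps,x_\eps),\\
\mu_J(\ud x)=\frac1\vartheta\Big(\int_0^\infty\gamma e^{-\gamma s}|J(s,x_\eps)|^2\,\ud s\Big)\ud x .
\end{gather*}

\begin{theorem}\label{T:Wave}
Consider any sequence of parameters $(N,\nu,\lambda)$ along which $\eps\to0$. Suppose that the initial data satisfy $\sup\int e^{-|x|/2}\,\ud\mu_J<\infty$ and that $\mu_J\to\mu$ vaguely. Then all conclusions of Theorem \ref{T:Main} hold for $v$. In particular,
\[
\int\psi\,|v|^2\Longrightarrow\int\psi\,Z^\mu\qquad\text{for all bounded $\psi$ with compact support.}
\]
At any point with $t>0$ and $j(t,x)\to0$,
\[
v(t,x)\Longrightarrow\xi\sqrt{Z^\mu(t,x)}\quad\text{if }N=1,\qquad
|v(t,x)|^2\Longrightarrow Z^\mu(t,x)\quad\text{if }N\to\infty,
\]
where $\xi$ is standard normal and independent of $Z^\mu$.
\end{theorem}

The proof is at the end of Section \ref{SS:Lemmas}.

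\begin{example}[Constant initial data]
Let $u_0$ be a constant unit vector and $u_1=0$. Then $J=u_0\cos\nu t$, and $\mu_J=\frac12\ud x$ for all values of the parameters. The limit is the KPZ equation with flat initial condition.
\end{example}

\begin{corollary}[Compactly supported initial data]\label{C:TW}
Let $N=\nu=1$, and fix $u_0,u_1\in C_c^\infty(\R)$, not both zero. Set $\mathfrak m=\mu_J(\R)$. Then for $t>0$, as $\lambda\to0$,
\[
\mathfrak m^{-1/2}e^{-\gamma t_\eps/2}\,u(t_\eps,x_\eps)\Longrightarrow\xi\sqrt{Z^{\delta_0}(t,x)} .
\]
If $F_{\rm GUE}$ is the Tracy--Widom distribution function, then for all $s\in\R$,
\[
\lim_{t\to\infty}\lim_{\lambda\to0}\Prob\Big(\log\frac{u(t_\eps,0)^2}{\mathfrak m}\le\gamma t_\eps-\frac t{24}+\Big(\frac t2\Big)^{1/3}s\Big)=F_{\rm GUE}(s).
\]
\end{corollary}

\begin{proof}
By Plancherel's theorem, $\|J(s,\cdot)\|_{L^2}$ is bounded in $s$ and
\[
\mathfrak m/(\gamma\eps)\to\tfrac12\big(\|u_0\|_{L^2}^2+\|u_1\|_{H^{-1}}^2\big)>0 .
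\]
The function $J$ is bounded, and $J(s,\cdot)$ vanishes for $|x|>s+K$. So $\mathfrak m^{-1/2}j(t,x)\to0$, and the probability measure $\mu_J/\mathfrak m$ has exponential tails on the scale $\eps$. Theorem \ref{T:Wave} applies to $\mathfrak m^{-1/2}u$ with $\mu=\delta_0$. The last statement follows because $(t/2)^{-1/3}(\log Z^{\delta_0}(t,0)+t/24)$ converges in law to $F_{\rm GUE}$ \cite{ACQ}.
\end{proof}

\subsection{Some lemmas for the convergence theorem}\label{SS:Lemmas}

The function $u(t/\gamma,x/\gamma)$ solves \eqref{E:Wave} with parameters $\nu/\gamma$ and $\lambda/\gamma$, and with the same $\ell$ and $\eps$. We may therefore assume in all proofs that
\[
\gamma=1,\qquad\ell^2=1+4\nu^2,\qquad\lambda^2=2\ell .
\]
Set $g_0=\lambda e^{-t/2}G$ and $C_0(a)=\int g_0(w)g_0(w+a)\,\ud w$. Let $\calK=\sum_{n\ge1}(\lambda^2G^2)^{\star n}$. The first lemma extends the formula for $\calK$ in \cite{CD}, which is the case $\nu=0$.

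\begin{lemma}\label{L:K}
We have $\|g_0\|_{L^2}=1$. On the cone $\{|x|<t\}$,
\[
\calK=\vartheta^{-1}\mathsf I_0(\tau)+\calK_1(\tau),
\]
where $|\calK_1|\le\ell$ and $\iint_{|x|<t}e^{-t}\calK_1^2\,\ud t\,\ud x\le K\log^2(1+\ell)$.
\end{lemma}

\begin{proof}
The spatial Fourier transform of $G$ is $\sin(\omega t)/\omega$, with $\omega=\sqrt{\nu^2+k^2}$. As in \cite{BS}, take the Laplace transform in time. With $z=s^2$,
\[
\iint e^{-st}\lambda^2G^2=\frac{\lambda^2}{2\pi}\int_\R\frac{2\,\ud k}{s(s^2+4\omega^2)}=\frac{\ell}{\sqrt{z(z+4\nu^2)}} .
\]
This equals $1$ at $s=1$, which is the first claim. For $s>1$, the transform of $\calK$ is
\[
\frac{\ell}{\sqrt{z(z+4\nu^2)}-\ell}=\frac{2/\vartheta}{z-1}+\int_0^{4\nu^2}\frac{\varsigma(r)\,\ud r}{z+r},\qquad
\varsigma(r)=\frac{\ell\sqrt{r(4\nu^2-r)}}{\pi\big(\ell^2+r(4\nu^2-r)\big)} .
\]
To check the equality, choose the branch of the square root that is analytic off $[-4\nu^2,0]$ and asymptotic to $z$. The left-hand side then vanishes at infinity, and its only pole is $z=1$, with residue $2/\vartheta$. Its imaginary part at $-r+i0$ is $-\pi\varsigma(r)$. Cauchy's formula gives the result.

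The function $\calK$ is Lorentz invariant, so it depends only on $\tau$. A function of $\tau$ is determined by its integrals in $x$, which form its Abel transform. The transforms of $\frac12\mathsf I_0(\tau)$ and $\frac12\mathsf J_0(\sqrt r\,\tau)$ are $1/(z-1)$ and $1/(z+r)$. This proves the decomposition, with
\[
\calK_1(\tau)=\frac12\int_0^{4\nu^2}\mathsf J_0(\sqrt r\,\tau)\,\varsigma(r)\,\ud r .
\]
Since $\varsigma(r)\le\ell/\big(\pi\sqrt{r(4\nu^2-r)}\big)$, we have $|\calK_1|\le\ell$. Plancherel's theorem for the Hankel transform gives
\[
\int_0^\infty\calK_1^2\,\tau\,\ud\tau=\frac12\int\varsigma^2\le\int_0^{2\nu^2}\frac{\ell^2\,\ud r}{\ell^2+2\nu^2r}\le K\log(1+\ell).
\]
In hyperbolic polar coordinates,
\[
\iint_{|x|<t} e^{-t}\calK_1^2=\int_0^\infty\!\calK_1^2\,\tau\int_\R e^{-\tau\cosh\varphi}\,\ud\varphi\,\ud\tau\le K\int_0^\infty\!\calK_1^2\,\Big(1+\log^+\frac1\tau\Big)\tau\,\ud\tau .
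\]
Use $|\calK_1|\le\ell$ for $\tau<1/\ell$ and the previous bound for $\tau\ge1/\ell$.
\end{proof}

\begin{lemma}\label{L:C}
We have
\[
\|\hat g_0\|_{L^\infty}^2\le\frac{32}\ell,\qquad\int_{t>0}C_0^2=\frac1\ell+\frac3{\ell^3},\qquad\Big(\int g_0C_0\Big)^2=\frac2{\ell^3}.
\]
The number $d_\ell=\int_\R\sup_x|C_0(t,x)|\,\ud t$ is bounded in $\ell$ and tends to $0$ as $\ell\to\infty$. Finally, $\int C_0^4\le Kd_\ell/\ell$.
\end{lemma}

\begin{proof}
At frequency $(s,k)$ we have $\lambda/|\hat g_0|=|\frac12+i(s-\omega)|\,|\frac12+i(s+\omega)|\ge\ell/4$, which gives the first bound. Let $Q=1+4\omega^2=\ell^2+4k^2$. For $t\ge0$, the spatial Fourier transform of $C_0$ is $\lambda^2c_k(t)$, where
\[
c_k(t)=\frac2Q\,e^{-t/2}\Big(\cos\omega t+\frac{\sin\omega t}{2\omega}\Big).
\]
That of $g_0$ is $-2\lambda c_k'(t)$. Direct integration gives
\[
\int_0^\infty\!c_k^2=\frac2{Q^2}+\frac8{Q^3},\quad-2\int_0^\infty\!c_kc_k'=\frac4{Q^2},\quad
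\int_\R\frac{\ud k}{Q^2}=\frac\pi{4\ell^3},\quad\int_\R\frac{\ud k}{Q^3}=\frac{3\pi}{16\ell^5}.
\]
The two identities follow from Plancherel's theorem.

The formula for $c_k$ also gives $|C_0(t,x)|\le(1+|t|/2)e^{-|t|/2}\le1$ and $\|C_0(t,\cdot)\|_{L^2}^2\le K/\ell$. So $d_\ell$ is bounded and $\int C_0^4\le Kd_\ell/\ell$. Fix $t>0$ and substitute $k=\nu r$. As $\nu\to\infty$, uniformly in $x$,
\[
C_0(t,x)=\frac{e^{-t/2}}\pi\int_\R\frac{e^{i\nu xr}\cos\big(\nu t\sqrt{1+r^2}\big)}{1+r^2}\,\ud r+o(1).
\]
On compact sets of $r$, the second derivatives of the phases are at least $c\nu t$ in absolute value. By van der Corput's lemma, $\sup_x|C_0(t,x)|\to0$. Dominated convergence gives $d_\ell\to0$.
\end{proof}

\begin{lemma}\label{L:Energy}
Let $0\le\theta\le1/8$ and $n(t)^2=\int e^{-\theta|x|}|J(t,x)|^2\,\ud x$. Then
\[
n(t)^2\le Ke^{t/2}\int_0^\infty e^{-s}n(s)^2\,\ud s,
\]
where $K$ does not depend on $\nu$, $N$, $\theta$ or the data.
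\end{lemma}

\begin{proof}
The operator $U_s=\cos\big(s\sqrt{\nu^2-\partial_x^2}\big)$ is a contraction of $L^2(\R)$ and enlarges supports by at most $|s|$. By decomposing $\R$ into unit intervals, we see that its norm on $L^2(e^{-\theta|x|}\ud x)$ is at most $K(1+|s|)^{1/2}e^{\theta|s|/2}\le Ke^{|s|/8}$. The identity $J(t)=2U_sJ(t-s)-J(t-2s)$ then gives
\[
n(t)\le Ke^{|s|/8}n(t-s)+n(t-2s).
\]
For $t\le1$, average over $s\in[-1,0]$ to get $n(t)^2\le K\int_0^3n^2$. For $t>1$, take $s=t/2$ and iterate, which gives $n(t)\le K(1+t)^Ke^{t/8}\sup_{[0,1]}n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:Wave}]
By the scaling of white noise, $v$ solves \eqref{E:Int} with
\[
g(t,x)=\eps^{-3/2}g_0(t/\eps^2,x/\eps).
\]
Take $\eta=\vartheta\eps^2$. Note that $1\le\vartheta\le2$, that $4\le N\ell\eps\le5$, and that $C(t,x)=C_0(t/\eps^2,x/\eps)$.

\emph{Assumption \ref{A:Loc}.} We have $\|g\|_{L^2}=1$ by Lemma \ref{L:K}, and
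\[
\|h\|_{L^2}^2=\frac{4(\ell^{-1}+3\ell^{-3})}{\vartheta^2N\eps}=1
\]
by Lemma \ref{L:C}. This is what determines $\eps$ in \eqref{E:Param}. The pointwise bound follows from $|g_0|\le\sqrt\ell\,e^{-(t+|x|)/4}$.

\emph{Assumption \ref{A:Ren}.} We have $\eta R(t,x)=\eps^{-1}\vartheta\,(e^{-t}\calK)(t/\eps^2,x/\eps)$, and we use Lemma \ref{L:K}. From $\mathsf I_0(\tau)\sim e^\tau/\sqrt{2\pi\tau}$ and $t-\tau\ge x^2/(2t)$, we get $e^{-t}\mathsf I_0(\tau)\le K(1+t)^{-1/2}e^{-x^2/(4t)}$. The contribution of $\mathsf I_0$ to $\eta R$ is therefore at most $K(t+\eps^2)^{-1/2}e^{-x^2/(4t)}$. It converges to $\hk$ locally uniformly, and hence in the weighted $L^2$ space by dominated convergence. The contribution of $\calK_1$ is at most $K\eps^{-2}\exp(-t/(2\eps^2)-|x|/(2\eps))$. The square of its weighted $L^2$ norm is at most $K\eps\log^2(1+\ell)$, which tends to $0$.

\emph{Assumption \ref{A:Disp}.} By Lemma \ref{L:C}, $\|\hat g\|_{L^\infty}^2\le32\eps^3/\ell\le K\eta^2N$, and
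\[
\frac1{\eta N}\int\sup_x|C|\,\ud t\le\frac{d_\ell}N,\qquad
\eta^2\|h^2\|_{L^2}^2\le\frac{Kd_\ell}{\eps N^2\ell}\le\frac{Kd_\ell}N,\qquad
\frac1N\Big(\int gh\Big)^2=\frac2{N(\ell^2+3)} .
\]
All three tend to $0$ as $N\ell\to\infty$.

\emph{Assumption \ref{A:Data}.} The measure in this assumption is $\mu_J$. Lemma \ref{L:Energy} with $\theta=\eps/2$ gives
\begin{equation}\label{E:jdecay}
\int e^{-|x|/2}|j(t,x)|^2\,\ud x\le Ke^{-t/(2\eps^2)}\int e^{-|x|/2}\,\ud\mu_J .
\end{equation}

Theorem \ref{T:Main} now applies. The pointwise statements follow from its parts (1) and (3), since $|\xi|^2/N\to1$ when $N\to\infty$.
\end{proof}

\section{Lyapunov exponents in the stochastic wave equation}\label{S:Lyap}

In this section, $o(1)$ denotes a quantity that tends to $0$ as $\eps\to0$, uniformly over $(N,\nu,\lambda)$.

\begin{theorem}\label{T:Mom}
Let $u_0$ be a constant unit vector and $u_1=0$. For every $p>0$, both $\underline m_p$ and $\overline m_p$ equal
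\[
\frac{p\gamma}2+\gamma\eps^2\left(\frac{p(p^2-4)}{192}+o(1)\right).
\]
\end{theorem}

\begin{theorem}\label{T:AS}
For each $\delta>0$ there is $\eps_0>0$ with the following property. If $\eps\le\eps_0$ and $(u_0,u_1)\in L^2\times H^{-1}$ is non-zero with compact support, then almost surely
\[
\limsup_{t\to\infty}\left|\frac1t\log\big\|(u,\partial_tu)(t)\big\|_{L^2\times H^{-1}}-\Big(\frac\gamma2-\frac{\gamma\eps^2}{48}\Big)\right|\le\delta\gamma\eps^2 .
\]
\end{theorem}

\begin{remark}
The usual criterion for intermittency, namely $m_1=0$ and $\underline m_2>0$, does not apply here, because $\underline m_1>0$ for small $\eps$. Theorem \ref{T:Mom} gives instead $\overline m_1<\overline m_2/2$. The function $p\mapsto\overline m_p$ is convex and vanishes at $0$. It follows that for small $\eps$, $p\mapsto\overline m_p/p$ is strictly increasing on all of $[2,\infty[\,$.
\end{remark}

\subsection{A uniform approximation}

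Let $\Delta_k=[k,k+1[\,$, and set $S_{t,k}(f)=\int_t^{t+1}\!\int_{\Delta_k}f$ and $S_{t,k}=S_{t,k}(|v|^2)$. For fixed $q>0$, the numbers $\chi_N=\E(|\xi|^2/N)^q$ are bounded above and below by positive constants.

\begin{lemma}\label{L:Uniform}
Fix $T,q,K_0>0$ and a continuous function $\Psi$ on $\R_+$ with polynomial growth. Uniformly over all initial data with $\int e^{-|x|/2}\ud\mu_J\le K_0$,
\[
\E\Psi(S_{T,0})=\E\Psi\big(S_{T,0}(Z^{\mu_J})\big)+o(1),\qquad
\E|I(T,0)|^{2q}=\chi_N\,\E Z^{\mu_J}(T,0)^q+o(1).
\]
\end{lemma}

\begin{proof}
Any sequence of such data has a subsequence along which $\mu_J$ converges vaguely to some $\mu$. By Theorem \ref{T:Wave}, including the moment bounds, both formulas hold with $Z^\mu$ in place of $Z^{\mu_J}$. Write $Z^{\mu_J}$ as the integral of the fundamental solution against $\mu_J$ (see the appendix). The integrand is continuous in the starting point and its moments have Gaussian decay. So the two functionals of $Z^{\mu_J}$ converge to those of $Z^\mu$ in every $L^r(\Omega)$.
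\end{proof}

Recall that $v_t(a)=\E[v(a)|\calF_t]$. For $t_a\ge t$, this is the rescaled homogeneous solution started from the state at time $t$. Define
\[
\mu_t(\ud x)=\Big(\eta^{-1}\int_t^\infty|v_t(s,x)|^2\,\ud s\Big)\ud x .
\]
Given $\calF_t$, the field $v(t+\cdot,\cdot)$ solves \eqref{E:Int} with $j=v_t(t+\cdot,\cdot)$ and an independent noise. The corresponding measure $\mu_J$ is $\mu_t$.

Fix $q>0$. For the constant data of Theorem \ref{T:Mom}, set
\[
\Theta(t)=\E\,\mu_t(\Delta_0)^q,\qquad\Sigma(t)=\E S_{t,0}^q .
\]
For compactly supported data, set instead
\[
\Theta(t)=\sum_k\E\,\mu_t(\Delta_k)^q,\qquad\Sigma(t)=\sum_k\E S_{t,k}^q .
\]
These quantities are finite, by the a priori moment bounds and finite propagation speed. Let $c_T$ and $K_T$ be the constants of Lemma \ref{L:SHE}. Both are of the form $\exp(\Lambda(q)T+o(T))$ as $T\to\infty$.

\begin{proposition}\label{P:Iterate}
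Let $T\ge3$. For all $\eps\le\eps_0(T,q)$ and all $t\ge0$,
\begin{equation}\label{E:Iterate}
\tfrac12c_T\,\Theta(t)\le\Sigma(t+T)\le2K_T\,\Theta(t).
\end{equation}
\end{proposition}

\begin{proof}
The equation is linear and translation invariant, so Lemma \ref{L:Uniform} can be applied conditionally on $\calF_t$ after shifting and normalizing the data. Combined with Lemma \ref{L:SHE}, it gives
\[
c_T\,\mu_t(\Delta_{k+l})^q-r_k\le\E\big[S_{t+T,k}^q\,\big|\,\calF_t\big]\le\sum_nw_T(n)\,\mu_t(\Delta_{k+n})^q+r_k .
\]
Here $\sum_nw_T(n)\le K_T$ and, with a deterministic $o(1)$,
\[
r_k=o(1)\Big(\int e^{-|x-k|/2}\,\ud\mu_t\Big)^q\le o(1)\sum_ne^{-c|n|}\mu_t(\Delta_{k+n})^q .
\]
Take expectations. For constant data use spatial stationarity, and for compactly supported data sum over $k$. In both cases the total error is $o(1)\Theta(t)$.
\end{proof}

\subsection{Proof of Theorem \ref{T:Mom}}

Let $q=p/2$, so that $\Lambda(q)=p(p^2-4)/192$. We must show that the upper and lower exponential growth rates of $t\mapsto\E|v(t,0)|^{2q}$ are $\Lambda(q)+o(1)$.

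Apply \eqref{E:Iterate} with a given $T>3$ and with $3$. For small $\eps$ and all $t\ge0$,
\[
\frac{c_T}{4K_3}\le\frac{\Sigma(t+T)}{\Sigma(t+3)}\le\frac{4K_T}{c_3}.
\]
The function $\Sigma$ is positive and continuous. Its upper and lower growth rates therefore lie between $(T-3)^{-1}\log(c_T/(4K_3))$ and $(T-3)^{-1}\log(4K_T/c_3)$. Since $T$ is arbitrary, both are $\Lambda(q)+o(1)$. It remains to pass from $\Sigma$ to point values.

\emph{Upper bound.} The BDG inequality for continuous martingales holds for every positive exponent, so
\[
\E|v(t,0)|^{2q}\le K\big(e^{-qt/\eps^2}+\E V(t,0)^q\big).
\]
By Assumption \ref{A:Loc}, for fixed parameters there is a finite $K'$ such that
\[
V(t,0)\le K'\sum_{n\ge1}\sum_{k}e^{-cn/\eta-|k|}S_{t-n,k}.
\]
Use Minkowski's inequality if $q\ge1$, and subadditivity of $x\mapsto x^q$ if $q<1$. When $\eps$ is small, the factor $e^{-cn/\eta}$ dominates the growth or decay of $\Sigma$. Hence the upper growth rate of $\E|v(t,0)|^{2q}$ is at most that of $\Sigma$.

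\emph{Lower bound.} Let $a=(t+3,0)$. By positivity and continuity of the fundamental solution of \eqref{E:SHE}, $\E Z^\mu(3,0)^q\ge c\,\mu(\Delta_0)^q$. The second formula of Lemma \ref{L:Uniform}, used as in Proposition \ref{P:Iterate}, gives
\[
\E|v(a)-v_t(a)|^{2q}\ge c\,\Theta(t).
\]
If $q\ge1$, then $\|v(a)-v_t(a)\|_{2q}\le2\|v(a)\|_{2q}$. If $q<1$, then stationarity, Jensen's inequality and \eqref{E:jdecay} give
\[
\E|v_t(a)|^{2q}\le\E\Big(\int_0^1|v_t(t+3,x)|^2\,\ud x\Big)^q\le o(1)\,\Theta(t).
\]
In either case, $\E|v(t+3,0)|^{2q}\ge c\,\Theta(t)\ge c'\,\Sigma(t+3)$ for small $\eps$ and all $t$. \qed

\subsection{Proof of Theorem \ref{T:AS}}

Let $\calE_t=\mu_t(\R)$. For fixed parameters, Plancherel's theorem shows that $\calE_t$ is comparable to $e^{-t_\eps}\|(u,\partial_tu)(t_\eps)\|_{L^2\times H^{-1}}^2$, with deterministic constants. So we must prove that almost surely, the upper and lower limits of $t^{-1}\log\calE_t$ are $-1/24+o(1)$.

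Because the data have compact support, the test function $\phi\equiv1$ is allowed in \eqref{E:Bracket} and \eqref{E:Basic1}. Integrating \eqref{E:Ito} in $a$ and using $\int P=1$, we find
\[
\calE_t=\calE_0+\Xi_t(1).
\]
Thus $\calE$ is a non-negative continuous martingale. We shall also use that $(u,\partial_tu)$ is a strong Markov process in $L^2\times H^{-1}$. This is standard, since multiplication by an $L^2$ function is a Hilbert--Schmidt operator from $L^2(\R)$ to $H^{-1}(\R)$.

\emph{Step 1: upper bound.} For $0<q<1$ we have $\E\calE_t^q\le\Theta(t)$. By \eqref{E:Iterate},
\[
\Theta(t+T-3)\le\frac2{c_3}\Sigma(t+T)\le\frac{4K_T}{c_3}\Theta(t).
\]
The maximal inequality for the supermartingale $\calE^q$ and the Borel--Cantelli lemma give
\[
\limsup_{t\to\infty}\frac1t\log\calE_t\le\frac{\log(4K_T/c_3)}{q(T-3)}\qquad\text{a.s.}
\]
As $T\to\infty$, the right-hand side tends to $(q^2-1)/24$. It is therefore arbitrarily close to $-1/24$ if we take first $q$ small and then $T$ large.

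\emph{Step 2: control of downward fluctuations.} In Steps 2 and 3, the estimates are uniform over compactly supported data with $\calE_0=1$. Apply \eqref{E:Basic1} with $\phi\equiv1$, so that $b=2$. By \eqref{E:Neumann} and Young's inequality, $\alpha_s\le K\int_0^s\!\int(\eta R)^2$ for $s\le1$. By Lemma \ref{L:Energy} with $\theta=0$, the bound \eqref{E:Schur} holds for $F=|j|^2$, so $\varrho=o(1)$. Hence there is $s_0>0$ such that $\E\langle\calE\rangle_{s_0}\le1/8$ for small $\eps$.

By Doob's inequality, $\calE$ falls to half of its initial value within time $s_0$ with probability at most $1/2$. The strong Markov property at the successive halving times gives
\begin{equation}\label{E:Halving}
\Prob\Big(\inf_{t\le T}\calE_t\le2^{-n}\Big)\le\Prob\big(\mathrm{Bin}(n,\tfrac12)\le T/s_0\big).
\end{equation}
For fixed $T$, this decays exponentially in $n$. Since also $\E\calE_T=1$, the second moment of $\log\calE_T$ is uniformly bounded.

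\emph{Step 3: the mean of $\log\calE_T$.} Fix $T\ge3$. By \eqref{E:Renewal}, $\E|v|^2=|j|^2+R\star|j|^2$. Restarting at time $T$, we get $\E[\sum_kS_{T,k}|\calF_T]\le K_1\calE_T$, where $K_1$ does not depend on $T$. By \eqref{E:Halving}, there is $\delta_T>0$ such that
\[
\E\log\calE_T\ge\E\log(\delta_T+K_1\calE_T)-\log K_1-1 .
\]
Define a probability vector by
\[
\pi_k=\int\varpi_k\,\ud\mu_J,\qquad\varpi_k(x)=\frac{e^{-|x-k|/2}}{\sum_ne^{-|x-n|/2}} .
\]
Two applications of Jensen's inequality give
\[
\E\log(\delta_T+K_1\calE_T)\ge\sum_k\pi_k\,\E\log\Big(\delta_T+\frac{S_{T,k}}{\pi_k}\Big)
\ge\sum_k\pi_k\,\E\log\frac{S_{T,k}(Z^{\mu_J})}{\pi_k}-o(1),
\]
where the last inequality is Lemma \ref{L:Uniform} for the data shifted by $k$ and divided by $\sqrt{\pi_k}$.

Let $\varpi'_k(x)=S_{T,k}(\hk(\cdot,\cdot-x))$ and $\pi'_k=\int\varpi'_k\,\ud\mu_J$. The ratio $S_{T,k}(Z^{\mu_J})/\pi'_k$ is an average of random variables distributed as $\calZ_t$, $t\in[T,T+1]$, in the notation of the appendix. By Jensen's inequality and \eqref{E:Known}, the mean of its logarithm is at least $-T/24-o(T)$. Next, $\varpi'_k(x)\ge cT^{-1/2}e^{-(x-k)^2}$. By the convexity of relative entropy,
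\[
\sum_k\pi_k\log\frac{\pi'_k}{\pi_k}\ge\int\sum_k\varpi_k\log\frac{\varpi'_k}{\varpi_k}\,\ud\mu_J\ge-K\log T .
\]
Altogether, for $\eps\le\eps_0(T)$,
\begin{equation}\label{E:MeanLog}
\E\log\calE_T\ge-T/24-o(T),
\end{equation}
where the term $o(T)$ depends only on $T$.

\emph{Step 4: lower bound.} By linearity and the Markov property, the increments $\log(\calE_{(n+1)T}/\calE_{nT})$ have conditional means bounded below by the right-hand side of \eqref{E:MeanLog}. By Step 2, their conditional variances are bounded. The strong law for martingale differences gives
\[
\liminf_{n\to\infty}\frac{\log\calE_{nT}}{nT}\ge-\frac1{24}-\frac{o(T)}T\qquad\text{a.s.}
\]
Intermediate times are controlled by \eqref{E:Halving} and the Borel--Cantelli lemma. Taking $T$ large completes the proof. \qed

\appendix
\section{Some facts on the parabolic Anderson model}

We use the following results from \cite{AJRS}. Equation \eqref{E:SHE} has a fundamental solution $\calZ(s,y;t,x)$, $s<t$, which is continuous and strictly positive, and
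\[
Z^\mu(t,x)=\int\calZ(0,y;t,x)\,\mu(\ud y).
\]
It satisfies the Chapman--Kolmogorov identity, it is independent over disjoint time intervals, and its law is translation invariant. The law of $\calZ(0,y;t,x)/\hk(t,x-y)$ does not depend on $x,y$, and we write $\calZ_t$ for a variable with this law. Its moments are locally bounded in $t$. For every $q$, the supremum of $\calZ(0,y;t,x)$ over $t\in[1,2]$, $y\in\Delta_0$ and $x\in\Delta_k$ has $L^q(\Omega)$ norm at most $Ke^{-ck^2}$.

As $t\to\infty$, for every $q>0$,
\begin{equation}\label{E:Known}
\log\E\calZ_t^q=\Lambda(q)t+o(t),\qquad\E\log\calZ_t\ge-t/24-o(t),
\end{equation}
with $\Lambda$ as in \eqref{E:Kardar}. The first statement is due to Das and Tsai \cite{DT}. The second follows from the lower tail bounds of Corwin and Ghosal \cite{CG}, by which the negative part of $t^{-1/3}(\log\calZ_t+t/24)$ has bounded mean for large $t$.

\begin{lemma}\label{L:SHE}
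Fix $q>0$. For $T\ge3$ there are an integer $l$ and numbers $w_T(n)\ge0$ such that for all initial measures $\mu$,
\[
c_T\,\mu(\Delta_l)^q\le\E S_{T,0}(Z^\mu)^q\le\sum_nw_T(n)\,\mu(\Delta_n)^q,\qquad\sum_nw_T(n)\le K_T .
\]
Here $c_T=cT^{-q/2}\,\E\calZ_T^q$ and $K_T=KT^{1/2}\,\E\calZ_T^q$, and $c,K$ depend only on $q$.
\end{lemma}

\begin{proof}
Let $B_{l,k}=\int_{\Delta_l}\ud y\int_{\Delta_k}\ud x\;\calZ(1,y;T-1,x)$. We use the Chapman--Kolmogorov identity at times $1$ and $T-1$, which produces three independent factors. For lower bounds, we keep one pair of unit intervals and replace the outer factors by their infima, which are positive. For upper bounds, we sum over all pairs and replace the outer factors by their suprema. Sums are estimated by Minkowski's inequality if $q\ge1$ and by subadditivity if $q<1$.

Applied to $\calZ(0,l;T,k)$ from below and to $\calZ(0,0;T,0)$ from above, this gives
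\[
\E B_{l,k}^q\le K\,\hk(T,k-l)^q\,\E\calZ_T^q,\qquad\hk(T,0)^q\,\E\calZ_T^q\le K\sup_l\E B_{l,0}^q .
\]
Applied to $S_{T,0}(Z^\mu)$ from below, it gives $\E S_{T,0}(Z^\mu)^q\ge c\,\mu(\Delta_l)^q\,\E B_{l,0}^q$ for every $l$. An $l$ that attains at least half of the supremum yields the lower bound of the lemma.

From above, with $r=q\wedge1$, it gives
\[
\big(\E S_{T,0}(Z^\mu)^q\big)^{r/q}\le K\big(\E\calZ_T^q\big)^{r/q}\sum_{n,l,k}\mu(\Delta_n)^r\,e^{-c(l-n)^2}\,\hk(T,k-l)^r\,e^{-ck^2}.
\]
The sum of the coefficients of $\mu(\Delta_n)^r$ inside the last sum is at most $KT^{(1-r)/2}$. This proves the upper bound if $q\le1$. If $q>1$, raise both sides to the power $q$ and apply Jensen's inequality.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{AJRS} T. Alberts, C. Janjigian, F. Rassoul-Agha and T. Sepp\"al\"ainen. The Green's function of the parabolic Anderson model and the continuum directed polymer. arXiv:2208.11255.

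\bibitem{AKQ} T. Alberts, K. Khanin and J. Quastel. The intermediate disorder regime for directed polymers in dimension $1+1$. \emph{Ann. Probab.} 42, 2014.

\bibitem{ACQ} G. Amir, I. Corwin and J. Quastel. Probability distribution of the free energy of the continuum directed random polymer in $1+1$ dimensions. \emph{Comm. Pure Appl. Math.} 64, 2011.

\bibitem{BN} G. Bal and A. Nair. Complex Gaussianity of long-distance random wave processes. arXiv:2402.17107.

\bibitem{BCW} R. M. Balan, L. Chen and J. Wang. Exact super-exponential moment growth for the one-dimensional hyperbolic Anderson model: Skorohod regime. arXiv:2611.37647.

\bibitem{BS} R. M. Balan and J. Song. Second order Lyapunov exponents for parabolic and hyperbolic Anderson models. \emph{Bernoulli} 25, 2019.

\bibitem{BG} L. Bertini and G. Giacomin. Stochastic Burgers and KPZ equations from particle systems. \emph{Comm. Math. Phys.} 183, 1997.

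\bibitem{CCPS} R. Carminati, H. Chen, R. Pierrat and B. Shapiro. Universal statistics of waves in a random time-varying medium. \emph{Phys. Rev. Lett.} 127, 2021.

\bibitem{CF} S. Cerrai and M. Freidlin. Smoluchowski--Kramers approximation for a general class of SPDEs. \emph{J. Evol. Equ.} 6, 2006.

\bibitem{CD} L. Chen and R. C. Dalang. Moment bounds in spde's with application to the stochastic wave equation. arXiv:1401.6506.

\bibitem{CDheat} L. Chen and R. C. Dalang. Moments and growth indices for the nonlinear stochastic heat equation with rough initial conditions. \emph{Ann. Probab.} 43, 2015.

\bibitem{CGS} L. Chen, Y. Guo and J. Song. Moments and asymptotics for a class of SPDEs with space-time white noise. arXiv:2206.10069.

\bibitem{CJKS} D. Conus, M. Joseph, D. Khoshnevisan and S.-Y. Shiu. Intermittency and chaos for a stochastic non-linear wave equation in dimension 1. arXiv:1112.1909.

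\bibitem{CG} I. Corwin and P. Ghosal. Lower tail of the KPZ equation. \emph{Duke Math. J.} 169, 2020.

\bibitem{DM} R. C. Dalang and C. Mueller. Intermittency properties in a hyperbolic Anderson problem. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 45, 2009.

\bibitem{DT} S. Das and L.-C. Tsai. Fractional moments of the stochastic heat equation. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 57, 2021.

\bibitem{HQ} M. Hairer and J. Quastel. A class of growth models rescaling to KPZ. \emph{Forum Math. Pi} 6, 2018.

\bibitem{JS} J. Jacod and A. N. Shiryaev. \emph{Limit Theorems for Stochastic Processes}. Second edition, Springer, 2003.

\bibitem{Kardar} M. Kardar. Replica Bethe ansatz studies of two-dimensional interfaces with quenched random impurities. \emph{Nuclear Phys. B} 290, 1987.

\bibitem{KS} N. Konno and T. Shiga. Stochastic partial differential equations for some measure-valued diffusions. \emph{Probab. Theory Related Fields} 79, 1988.

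\bibitem{MKSW} E. Medina, M. Kardar, Y. Shapir and X. R. Wang. Interference of directed paths in disordered systems. \emph{Phys. Rev. Lett.} 62, 1989.

\bibitem{Nak} M. Nakashima. Free energy of directed polymers in random environment in $1+1$-dimension at high temperature. \emph{Electron. J. Probab.} 24, 2019.

\bibitem{Walsh} J. B. Walsh. An introduction to stochastic partial differential equations. \emph{Lecture Notes in Math.} 1180, Springer, 1986.

\end{thebibliography}

\end{document}
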